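\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\RCD}{RCD}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\mm}{\mathfrak m}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}
\title[Maximizing sequences for a negative Yamabe invariant]{Thick-thin decomposition of maximizing sequences for a negative Yamabe invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed manifold of dimension $n\geq3$ with Yamabe invariant $\sigma<0$. We prove that any maximizing sequence for $\sigma$, after a perturbation which tends to zero in measure and after passing to a subsequence, splits along hypersurfaces of vanishing area into two parts. One part collapses. The other converges in the pointed measured Gromov-Hausdorff topology to noncollapsed $\RCD(\sigma/n,n)$ spaces. No bound on the diameter, on the Ricci curvature or on an isoperimetric constant is assumed, and there is no spin condition. This carries the convergence modulo excision of Huisken-Ilmanen and Dong-Song to a variational problem whose solution is not known in advance.
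\end{abstract}
\maketitle

\section{Introduction}

The Yamabe invariant of a closed manifold $M$ of dimension $n\geq 3$ is
$$\sigma(M):=\sup_{[g]}\ \inf\Big\{\int_MR_h\,dV_h:\ h\in[g],\ \Vol(h)=1\Big\}.$$
This minimax comes from Yamabe's attempt to construct Einstein metrics, see \cite{Sch89}. When $\sigma(M)<0$, it equals the supremum of $\min R_g$ over unit volume metrics, and a metric attaining it is Einstein. The invariant is negative for closed hyperbolic $3$-manifolds \cite{Per02,KL08}, for complex surfaces of general type \cite{LeB99}, and, by the preprint \cite{OAI26}, for oriented manifolds of positive simplicial volume.

The supremum is often not attained, and maximizing sequences can be very degenerate. They may carry necks, wells and bubbles, and drawstrings \cite{KX23,KSX23} can distort distances drastically. The same phenomena occur for asymptotically flat manifolds of small mass. In their discussion of Bartnik's minimization problem, Huisken-Ilmanen \cite[Section 9]{HI01} proposed to remove a region with small boundary area before taking a limit. Dong-Song \cite{DS25} proved that the remaining region converges to $\mathbb R^3$, and Wang-Zhang \cite{WZ26} extended this to all dimensions. In these theorems the limit is known beforehand. For an existence problem one needs a compactness theorem which produces the limit. The basic question, studied by Anderson in low dimensions \cite{And99,And06}, is the following.

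\begin{ques}\label{ques}
If $\sigma(M)<0$, does a suitable maximizing sequence decompose into a collapsing part and a part converging to possibly singular Einstein spaces?
\end{ques}

We obtain such a decomposition in every dimension, with the Einstein equation replaced by the corresponding sharp lower bound on the Ricci curvature. The manifold is allowed to vary.

\begin{thm}\label{main}
Let $M_j$ be closed connected $n$-manifolds, $n\geq3$, with $\sigma(M_j)\to\sigma<0$. Let $g_j$ be unit volume metrics on $M_j$ with $\min R_{g_j}\to\sigma$. After passing to a subsequence, there are unit volume metrics $\hat g_j$ with
$$\min R_{\hat g_j}\to\sigma,\qquad \Vol_{g_j}\{|\hat g_j-g_j|_{g_j}>\epsilon\}\to0\quad\text{for every }\epsilon>0,$$
an at most countable, possibly empty, family of noncollapsed $\RCD(\sigma/n,n)$ spaces $(X_\alpha,d_\alpha,\cH^n)$, and disjoint compact sets $E_j^\alpha\subset M_j$, finitely many of them nonempty for each $j$, such that with respect to $\hat g_j$:
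\begin{enumerate}
\item $\sum_\alpha\Area(\partial E_j^\alpha)\to0$;
\item for each $\alpha$ and suitable basepoints, $E_j^\alpha$ with its own length metric and volume measure converges to $X_\alpha$ in the pointed measured Gromov-Hausdorff topology, and $\sum_\alpha|\Vol(E_j^\alpha)-\cH^n(X_\alpha)|\to0$;
\item $T_j:=M_j\setminus\bigcup_\alpha E_j^\alpha$ collapses: there is a closed set $S_j$ with $\Area(S_j)\leq C(n,\sigma)$ such that the largest volume of a component of $T_j\setminus S_j$ tends to $0$.
\end{enumerate}
\end{thm}

An $\RCD(\sigma/n,n)$ space is a metric measure space with Ricci curvature at least $\sigma/n$ and dimension at most $n$ in the synthetic sense. It is noncollapsed if its measure is $\cH^n$. Such spaces are rectifiable and their tangent cones are metric cones \cite{DPG18}. Thus a bound on the scalar curvature improves in the limit to a bound on the full Ricci tensor. The decomposition is the one which the theory of Cheeger-Colding \cite{CC97} gives for Einstein manifolds of bounded volume.

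Theorem \ref{main} falls short of Question \ref{ques} in one respect: we do not prove that the $X_\alpha$ are Einstein, or that they are smooth anywhere. A smooth metric with $\Ric\geq\sigma/n$ and $R=\sigma$ is Einstein, but we do not exclude that the scalar curvature increases in the limit. We also give no bound on the volume of $T_j$, which for all we prove may be all of $M_j$. The perturbation from $g_j$ to $\hat g_j$ serves only to rule out limits of lower dimension or higher multiplicity. The construction of $\RCD$ limits in Section \ref{s:limit} applies to the sequence $g_j$ itself.

In dimension three, Ricci flow determines $\sigma(M)$ when it is negative \cite{Per02,KL08}, and for hyperbolic $3$-manifolds Mondal-Yau \cite{MY26} prove stability outside sets of small volume. Lee-Naber-Neumayer \cite{LNN23} obtain limits in all dimensions under an additional almost Euclidean entropy bound; as in their work, we recover the limit distance from an energy. The closest method to ours is that of Wang-Zhang \cite{WZ26}. They apply the positive mass theorem to minimal graphs and use the identity of Schoen-Yau \cite{SY81} to bound Hessians. We borrow this idea in Lemma \ref{graph}, with a different equation.

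\subsection*{Outline of proof}
Almost maximality says that enlarging the metric cannot create much scalar curvature. We use two kinds of enlargement in Section \ref{s:est}. Bounded ones show that $\Ric\geq\sigma/n$ holds against bounded $H^1$ tensors, outside a set of small capacity. This does not suffice for a Bochner inequality, because gradients of solutions of the Poisson equation need not be bounded or lie in $H^1$. We therefore also enlarge the metric by a graph, chosen to solve a nonlinear resolvent equation. Its height function approximates the linear resolvent and has bounded Hessian in $L^2$ outside a set of small capacity.

In Section \ref{s:limit} we take an ultralimit of the Dirichlet energies, which requires no compactness. The limit satisfies the Bakry-\'Emery inequality, and its components of positive measure are $\RCD$ spaces. In Section \ref{s:GH} we show that the remainder collapses, and that $n$-dimensional components are Gromov-Hausdorff limits after excision, with multiplicity at least one.

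The last step is an upper bound on the multiplicity. In Section \ref{s:final} we freeze $g_j$ and maximize the Yamabe functional with a small penalty for moving away from $g_j$. The penalty is designed not to spoil the Ricci bound. The preceding results apply to this new maximizing sequence, whose limit maps almost isometrically to the smooth manifold $(M_j,g_j)$. The area formula then bounds the multiplicity, and we let $j\to\infty$.

\section{Preliminaries}

\subsection{Notations}
Area means $\cH^{n-1}$, and $\omega_n$ is the volume of the Euclidean unit ball. We set $q=\frac{2n}{n-2}$ and $a_n=\frac{4(n-1)}{n-2}>4$. The number $K$ stays in a fixed compact subset of $(0,\infty)$. Constants $c,C>0$ depend only on $n$ and on this subset, and in Sections \ref{s:limit} and \ref{s:GH} also on functions which have been fixed. We write $\Psi(\delta)$ for a quantity with the same dependence which tends to $0$ with $\delta$. Fix a Lipschitz function $\eta$ with values in $[0,1]$, supported in $[\frac12,2]$ and equal to $1$ on $[\frac34,\frac32]$. Finally,
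$$b(s):=(n-2)s-ns^{1-2/n}+2,\qquad\text{so that}\qquad c(\sqrt s-1)^2\leq b(s)\leq C(\sqrt s-1)^2 .$$

\subsection{Dirichlet forms and $\RCD$ spaces}
Let $\cE$ be a strongly local symmetric Dirichlet form on a finite measure space, with generator $L$, conservative semigroup $P_t$ and carr\'e du champ $\Gamma$. Put $\cD:=\{u:\ u,Lu\in L^\infty\}$. The Bakry-\'Emery inequality $\mathrm{BE}(-K,n)$ is
\begin{equation}\label{BE}
\int\tfrac12L\varphi\,\Gamma(u)+\varphi(Lu)^2+Lu\,\Gamma(\varphi,u)\ \geq\ \int\varphi\Big(\tfrac1n(Lu)^2-K\Gamma(u)\Big)
\end{equation}
for $u,\varphi\in\cD$ with $\varphi\geq0$. By density this is equivalent to the form used in \cite{AGS15}. We use the following results.

\smallskip
(R1) \cite[Corollary 2.3]{AGS15}. If \eqref{BE} holds and $0<t\leq1$, then $\Gamma(P_tf)\leq Ct^{-1}\|f\|_\infty^2$. If $\Gamma(u)\leq1$, then $\Gamma(P_tu)\leq e^{2Kt}$ and $|LP_tu|\leq Ct^{-1/2}$. No topology is needed here.

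(R2) \cite[Theorem 1.1]{AGS15}, \cite{EKS15,CM21}. Suppose in addition that the space is Polish, the measure has full support, the intrinsic distance of $\cE$ is complete and induces the topology, and bounded functions with $\Gamma\leq1$ have continuous representatives. Then the space is $\RCD(-K,n)$ and $\cE$ is its Cheeger energy.

(R3) \cite{MN19,GP21,BS20,BGHZ23}. An $\RCD(-K,n)$ space $(X,d,\mm)$ has an essential dimension $k\leq n$. Its cotangent module has dimension $k$, and for each $s>0$ almost all of $X$ is a countable union of sets $(1+s)$-bi-Lipschitz to subsets of $\mathbb R^k$. If $k=n$, then $\mm=\theta\cH^n$ for a constant $\theta$, which we call the \emph{multiplicity}. Sobolev maps are Lipschitz on compact sets exhausting almost all of $X$. Hence, by the area formula, if $\Xi\in W^{1,2}(X;\mathbb R^N)$, every Borel set $A$ has a $\sigma$-compact subset $A'$ of full measure such that $\Xi(A')$ is $\sigma$-compact and
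\begin{equation}\label{area}
\cH^n(\Xi(A'))\leq\theta^{-1}\int_A(\Gamma(\Xi)/n)^{n/2}d\mm\ \text{ if }k=n,\qquad \cH^n(\Xi(A'))=0\ \text{ if }k<n .
\end{equation}

(R4) \cite{DPG18}. In a noncollapsed $\RCD(-K,n)$ space, balls have at most the volume of the model balls. A sequence of pointed noncollapsed $\RCD(-K_j,n)$ spaces, with $K_j\to K$ and with unit balls at the basepoints of volume bounded below, subconverges to a noncollapsed $\RCD(-K,n)$ space in the pointed measured Gromov-Hausdorff topology.

\subsection{Extremal metrics}
Fix a small constant $c_0>0$. A closed manifold $(M,g)$ of volume at most $2$ is \emph{$(K,\delta)$-extremal} if for every smooth metric $g'\geq g$ there is a smooth $u>0$ with
\begin{equation}\label{ext}
\int\big(4|\nabla u|_{g'}^2+(R_{g'}-R_g)u^2+c_0(u-1)^2\big)dV_{g'}\leq2K\big(\Vol(g')-\Vol(g)\big)+\delta .
\end{equation}
We always take $\delta>0$ small.

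The model case is a unit volume metric with $R_g\geq-nK-\delta$, where $\sigma(M)=-nK$. Choose $u$ so that $u^{4/(n-2)}g'$ is the unit volume Yamabe metric of $[g']$. Then
$$\int\big(a_n|\nabla u|_{g'}^2+(R_{g'}-R_g)u^2+Kb(u^q)\big)dV_{g'}\leq2K(\Vol(g')-1)+\delta\int u^2dV_{g'} .$$
Since $u^2\leq2(u-1)^2+2$, the metric $g$ is $(K+\delta,2\delta)$-extremal.

Set $W=dV_{g'}/dV_g$ and $v=u\sqrt W$. Let $S=R_{g'}+2\Delta_{g'}\log W-|\nabla\log W|_{g'}^2$ be Perelman's weighted scalar curvature of $(g',dV_g)$. After an integration by parts, \eqref{ext} reads
\begin{equation}\label{ext2}
\int\big(4|\nabla v|_{g'}^2+(S-R_g)v^2+c_0(v-\sqrt W)^2\big)dV_g\leq2K\int(W-1)\,dV_g+\delta .
\end{equation}

\section{Estimates outside a set of small capacity}\label{s:est}

In this section $(M,g)$ is $(K,\delta)$-extremal, and norms and integrals refer to $g$ unless indicated.

\begin{lem}\label{ricci}
There is a smooth $\chi:M\to[0,1]$ with $\|1-\chi\|_{H^1}^2\leq C\delta$ such that, for every nonnegative Lipschitz symmetric $2$-tensor $k$,
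$$\int\chi\,\langle\Ric+Kg,k\rangle\geq-C\sqrt\delta\,\big(\|k\|_\infty+\|\nabla k\|_2\big).$$
\end{lem}

\begin{proof}
For a smooth tensor $h$ with $0\leq h\leq\frac12$, define $g'$ by $g'^{-1}=g^{-1}-h$. Writing the curvature of $g'$ by means of the connection of $g$ gives
$$S=R_g-\langle\Ric,h\rangle+\dv Z+O(|\nabla h|^2),\qquad|Z|\leq C|\nabla h|,$$
with dimensional constants. Also $W=1+\frac12\tr h+O(|h|^2)$. Insert this in \eqref{ext2} and integrate $\dv Z$ by parts. We find that for each $h$ there is $\rho=v^2$ with $\mathcal G(h,\rho)\leq\delta$, where
$$\mathcal G(h,\rho):=\int|\nabla\sqrt\rho|^2+\tfrac{c_0}2(\sqrt\rho-1)^2-\rho\big(\langle\Ric,h\rangle+C|\nabla h|^2\big)-K\tr h-C|h|^2 .$$

We claim that one $\rho$ works for all $h$. The functional is concave in $h$, and it is convex and $L^1$-lower semicontinuous in $\rho\geq0$. Suppose that finitely many inequalities $\mathcal G(h_l,\rho)<2\delta$ had no common solution. By separation, a convex combination of the functions $\mathcal G(h_l,\cdot)$ would be at least $2\delta$ everywhere. By concavity so would $\mathcal G(h,\cdot)$, for the same combination $h$ of the $h_l$, a contradiction. The set $\{\mathcal G(0,\cdot)\leq2\delta\}$ is compact in $L^1$. Hence there is $v\in H^1$, $v\geq0$, with $\mathcal G(h,v^2)\leq2\delta$ for all smooth $h$, and by approximation for all Lipschitz $h$. Taking $h=0$ gives $\|v-1\|_{H^1}^2\leq C\delta$.

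Since $v$ may be unbounded, we mollify it as in the theory of Markov uniqueness \cite{CF96}. Let $v_\epsilon(x)$ be the average of $v$ with weight $e^{-d(x,\cdot)/\epsilon}$. Then $|\nabla v_\epsilon|\leq2v_\epsilon/\epsilon$, and
$$\limsup_{\epsilon\to0}\big(\|\nabla v_\epsilon\|_2+\epsilon^{-1}\|v-v_\epsilon\|_2\big)\leq C\|\nabla v\|_2 .$$
Put $\kappa(s)=\eta(s)/s^2$. Where $\nabla\kappa(v_\epsilon)\neq0$ we have $v^2\leq8+2(v-v_\epsilon)^2$ and $|\nabla v_\epsilon|\leq4/\epsilon$. So $\limsup_{\epsilon\to0}\int v^2|\nabla\kappa(v_\epsilon)|^2\leq C$.

Now normalize $\|k\|_\infty+\|\nabla k\|_2=1$, take $h=\sqrt\delta\,\kappa(v_\epsilon)k$ and let $\epsilon\to0$. Since $v^2\kappa(v)^2\leq C$, we obtain
$$\int\eta(v)\langle\Ric,k\rangle+K\kappa(v)\tr k\geq-C\sqrt\delta .$$
As $|\kappa(v)-\eta(v)|\leq C|v-1|$, the function $\eta(v)$ has the required properties except smoothness. A sufficiently close smooth approximation in $H^1$ has them all.
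\end{proof}

\begin{lem}\label{graph}
Let $a=\sqrt\delta$ and let $f$ be smooth with $|f|\leq1$. There is a smooth solution $w$ of
\begin{equation}\label{eq:w}
\dv\Big(\frac{\nabla w}W\Big)=\frac{w-f}W+aw,\qquad W:=\sqrt{1+a^2|\nabla w|^2},
\end{equation}
with $|w|\leq1$ and $\int|\nabla w|^2/W\leq C$. There is a Lipschitz function $\zeta:M\to[0,1]$ such that
$$\|1-\zeta\|_{H^1}^2\leq C\delta,\qquad W\leq2\ \text{ on }\{\zeta>0\},\qquad\int_{\{\zeta>0\}}|\nabla^2w|^2\leq C .$$
\end{lem}

No derivative of $f$ enters these bounds. This is the purpose of the factor $1/W$ on the right of \eqref{eq:w}.

\begin{proof}
Let $g'=g+a^2dw^2$, so that $dV_{g'}=WdV_g$. The equation is $g'^{kl}\nabla_k\nabla_lw=w-f+aWw$. The maximum principle gives $|w|\leq1$. At a maximum of $|\nabla w|$ we have $\nabla^2w(\nabla w,\cdot)=0$, and differentiating the equation in the direction $\nabla w$ gives
$$aW|\nabla w|^2\leq\nabla f\cdot\nabla w-\Ric(\nabla w,\nabla w).$$
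This bounds $|\nabla w|$ in terms of $a$, $f$ and $g$. The linearized operator has negative zeroth order coefficient. So a solution exists by the continuity method applied to $tf$, $0\leq t\leq 1$, and the estimates of \cite[Chapters 6 and 13]{GT01}. Testing with $w$ gives $\int|\nabla w|^2/W\leq C$. Since $W-1\leq a^2|\nabla w|^2/W$, we get $\int(W-1)\leq C\delta$.

Write $X=\nabla w/W$, $H=\dv X$ and $H_0=(w-f)/W$. The graph of $aw$ in $M\times\mathbb R$ has metric $g'$, mean curvature $aH$, second fundamental form $A=a\nabla^2w/W$ and a unit normal $\nu$. The Gauss equation and the Jacobi equation for vertical translations are
\begin{gather*}
R_{g'}=R_g-2\Ric(\nu,\nu)+a^2H^2-|A|_{g'}^2,\\
W\Delta_{g'}W^{-1}+|A|_{g'}^2+\Ric(\nu,\nu)=-a^2X\cdot\nabla H .
\end{gather*}
Together they give the Schoen-Yau identity
$$S=R_g+|A|_{g'}^2+|\nabla\log W|_{g'}^2+a^2(H^2+2X\cdot\nabla H).$$
Let $v$ be given by \eqref{ext2}. We have $X\cdot\nabla H\geq X\cdot\nabla H_0$ and $|H_0|\leq2$. Since $|X|_{g'}=|\nabla w|$, we also have $|H_0\,X\cdot\nabla v|\leq2|X||\nabla v|_{g'}\leq2a^{-1}|\nabla v|_{g'}$. Integrating by parts,
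\begin{align*}
a^2\int v^2(H^2+2X\cdot\nabla H)&\geq a^2\int v^2(H^2-2HH_0)-4vH_0\,X\cdot\nabla v\\
&\geq-20a^2\int v^2-\int|\nabla v|_{g'}^2 .
\end{align*}
Use $v^2\leq2(v-\sqrt W)^2+2W$ and $(\sqrt W-1)^2\leq W-1$. Then \eqref{ext2} yields
$$\int|\nabla v|_{g'}^2+v^2|A|_{g'}^2+(v-1)^2\leq C\delta .$$
Set $\zeta=\eta(v)\eta(W)$. On its support, $g'\leq4g$, $v\geq\frac12$ and $|\nabla W|\leq a|\nabla^2w|\leq C|A|_{g'}$. The claims follow.
\end{proof}

\section{The limit space}\label{s:limit}

In this section and the next, $(M_i,g_i)$ is $(K_i,\delta_i)$-extremal, with $K_i\to K$ and $\delta_i\to0$. Limits in $i$ are taken along a nonprincipal ultrafilter $\omega$, and ``for large $i$'' means for $\omega$-almost every $i$. The usual diagonal arguments are available.

\subsection{The limit energy}
Let $(\Omega,\mm)$ be the Loeb measure space of the sequence. Thus $L^\infty(\Omega)$ is the algebra of uniformly bounded sequences of measurable functions on the $M_i$, modulo those tending to $0$ in $L^2$, and $\int f\,d\mm=\lim\int f_i$. For $p=1,2$, the space $L^p(\Omega)$ is its closure among $L^p$-bounded sequences, and consists of the sequences with $|f_i|^p$ uniformly integrable along $\omega$. We write $f_i\to f$ if $(f_i)$ represents $f$.

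For $u\in L^2(\Omega)$ define
$$\cE(u):=\inf\Big\{\lim\int|\nabla u_i|^2:\ u_i\to u\Big\},\qquad V:=\{\cE<\infty\}.$$
By diagonal arguments, $\cE$ is lower semicontinuous and the infimum is attained. We call the minimizing sequences \emph{optimal}. A sequence $u_i\to u$ of bounded energy is optimal exactly when $\int\nabla u_i\cdot\nabla z_i\to0$ for all $z_i\to0$ of bounded energy. Hence $\cE$ is quadratic, and $\cE(u,\varphi)=\lim\int\nabla u_i\cdot\nabla\varphi_i$ as soon as one of the two sequences is optimal and the other has bounded energy. It is clearly Markovian. From now on, $\Omega$ carries the $\sigma$-algebra generated by $V$. Then $V$ is dense in $L^2$, and $\cE$ is a conservative Dirichlet form.

Let $f\in L^\infty$ be represented by smooth uniformly bounded $f_i$. The sequence $u_i=(1-\Delta)^{-1}f_i$ is optimal and represents $u=(1-L)^{-1}f$. Every $u\in\cD$ arises in this way. If $|f_i|\leq1$, let $w_i,\zeta_i$ be given by Lemma \ref{graph}; for general $u\in\cD$, normalize $f$ first and then rescale $w_i$. We call the $w_i$ the \emph{approximants} of $u$. We often omit the index $i$ under integrals.

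\begin{lem}\label{approx}
We have $w_i\to u$, and $\nabla w_i-\nabla u_i$ tends to $0$ in measure. The functions $|\nabla u_i|^2$ are uniformly integrable along $\omega$.
\end{lem}

\begin{proof}
Let $\xi=\zeta\min\{1,(2-|\nabla w|/\Lambda)_+\}$. By Lemma \ref{graph}, $\lim\|1-\xi\|_{H^1}^2\leq C\Lambda^{-2}$. Since $u_i$ and $\Delta u_i$ are bounded, testing the equation of $u_i$ with $(1-\xi)^2u_i$ gives $\lim\int(1-\xi)^2|\nabla u_i|^2\leq C\Lambda^{-2}$.

Next test the difference of \eqref{eq:w} and $\Delta u_i=u_i-f_i$ with $\xi^2(w_i-u_i)$. On the support of $\xi$ we have $W\to1$ uniformly, and $\nabla w/W$ and $\nabla u_i$ are bounded in $L^2$. Therefore
$$\lim\int\xi^2\big(|\nabla w_i-\nabla u_i|^2+(w_i-u_i)^2\big)\leq C\lim\|\nabla\xi\|_2\leq C/\Lambda .$$
Write $\nabla u_i=(1-\xi)\nabla u_i+\xi(\nabla u_i-\nabla w_i)+\xi\nabla w_i$. The last term is bounded by $2\Lambda$. Letting $\Lambda\to\infty$ proves the lemma.
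\end{proof}

Since $\cD$ is dense in $V$, for any optimal sequence $u_i\to u$ the functions $|\nabla u_i|^2$ represent an element $\Gamma(u)\in L^1$. It is measurable for our $\sigma$-algebra, because the functions $\xi|\nabla w_i|$ above have bounded energy.

If $u_i$ is optimal, $z_i\to0$, $\varphi_i$ is uniformly bounded, and $z_i,\varphi_i$ have bounded energy, then
\begin{equation}\label{orth}
\int\varphi_i\nabla u_i\cdot\nabla z_i\to0 .
\end{equation}
Indeed, by uniform integrability we may truncate $z_i$ at $\pm1$. The integral is then $\int\nabla u_i\cdot\nabla(\varphi_iz_i)-z_i\nabla u_i\cdot\nabla\varphi_i$, and both terms tend to $0$. By \eqref{orth}, $F(u_i)$ is optimal whenever $F'$ and $F''$ are bounded. So the chain rule holds, and $\cE$ is strongly local with carr\'e du champ $\Gamma$. Also by \eqref{orth}, for any $u_i\to u$ and any uniformly bounded $0\leq\varphi_i\to\varphi$, both of bounded energy,
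\begin{equation}\label{lsc}
\int\varphi\,\Gamma(u)\,d\mm\leq\lim\int\varphi_i|\nabla u_i|^2 .
\end{equation}

\begin{prop}\label{bochner}
The form $\cE$ satisfies $\mathrm{BE}(-K,n)$. Moreover, let $u\in\cD$ with $\Gamma(u)\leq1$ and let $\epsilon>0$. There are Lipschitz functions $\xi_i:M_i\to[0,1]$ with $\|1-\xi_i\|_{H^1}\to0$ such that $|\nabla w_i|^2\leq1+3\epsilon$ on $\{\xi_i>0\}$.
\end{prop}

\begin{proof}
Let $\gamma:[0,\infty)\to[0,1]$ be smooth with compact support; under integrals it stands for $\gamma(|\nabla w_i|^2)$. Let $0\leq\varphi_i\to\varphi\in\cD$ be optimal, Lipschitz and uniformly bounded. Put $\vartheta=\chi\zeta$, with $\chi$ from Lemma \ref{ricci}, and $\psi=\vartheta\varphi\gamma$. Bochner's formula on $M_i$ gives
$$\int\psi\big(|\nabla^2w|^2+\Ric(\nabla w,\nabla w)\big)+\nabla^2w(\nabla\psi,\nabla w)=\int\psi(\Delta w)^2+\Delta w\,\nabla\psi\cdot\nabla w .$$
On the support of $\psi$, the gradient of $w$ is bounded and its Hessian is bounded in $L^2$. There \eqref{eq:w} gives $|\Delta w-\ell|\leq C\sqrt{\delta_i}(1+|\nabla^2w|)$, where $\ell_i:=w_i-f_i\to Lu$. The terms containing $\nabla\vartheta$ tend to $0$. Lemma \ref{ricci} applies to $k=\zeta\varphi\gamma\,dw\otimes dw$, which is bounded in $L^\infty$ and in $H^1$. Hence
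\begin{multline}\label{weakB}
\lim\int\vartheta\big[\varphi\gamma|\nabla^2w|^2+\nabla^2w(\nabla(\varphi\gamma),\nabla w)\big]\\
\leq\lim\int\vartheta\big[\varphi\gamma(\ell^2+K|\nabla w|^2)+\ell\,\nabla(\varphi\gamma)\cdot\nabla w\big].
\end{multline}

First take $\gamma=1$ on $[0,\Lambda]$, with $|s\gamma'(s)|\leq\epsilon'$. The terms containing $\nabla\gamma$ are at most $C\epsilon'$, with $C$ independent of $\gamma$. Let $G$ be the primitive of $\gamma$ vanishing at $0$. Then
$$\gamma\nabla^2w(\nabla\varphi,\nabla w)=\tfrac12\nabla\varphi\cdot\nabla G(|\nabla w|^2).$$
The sequence $\vartheta G(|\nabla w|^2)$ has bounded energy and represents $G(\Gamma(u))$. So this term contributes $-\frac12\int L\varphi\,G(\Gamma(u))$. Use $|\nabla^2w|^2\geq(\Delta w)^2/n$ and Lemma \ref{approx}, then let $\Lambda\to\infty$ and $\epsilon'\to0$. We obtain \eqref{BE}.

For the second claim take $\varphi=1$. Let $\gamma$ vanish on $[0,1+\epsilon]$, increase to $1$ on $[1+\epsilon,1+2\epsilon]$, equal $1$ on $[1+2\epsilon,1+3\epsilon]$, and then decrease with $|s\gamma'|\leq\epsilon'$. The right side of \eqref{weakB} vanishes, as its integrand is bounded in $L^2$ and supported on a set of vanishing volume. Also
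$$\nabla^2w(\nabla\gamma,\nabla w)=2\gamma'|\nabla^2w(\nabla w,\cdot)|^2\geq-2\epsilon'|\nabla^2w|^2 .$$
Since $\epsilon'$ is arbitrary, the integral of $\vartheta|\nabla^2w|^2$ over $\{1+2\epsilon\leq|\nabla w|^2\leq1+3\epsilon\}$ tends to $0$. Let $\xi_i$ be $\vartheta$ times a cutoff function of $|\nabla w|^2$ which drops from $1$ to $0$ on that interval.
\end{proof}

\subsection{Components}
We need one consequence of the Li-Yau inequality. We recall its semigroup proof \cite{BQ99,BG11}, because $\Omega$ has no topology yet.

\begin{lem}\label{T}
For a large integer $k$, the Markov operator $T=(1-L)^{-k-1}$ satisfies $\Gamma(Tf)\leq C(Tf)^2$ for bounded $f\geq0$. Moreover $|Tu-u|\leq C$ if $\Gamma(u)\leq1$.
\end{lem}

\begin{proof}
Let $f\geq\epsilon>0$ and $\varphi\geq0$ be bounded functions which have been mollified by the semigroup. By (R1) they lie in $\cD$ and have bounded $\Gamma$. Put $\tau=t-s$, $p=P_\tau f$ and $\Phi(s)=\int P_s\varphi\;p\,\Gamma(\log p)$. By the chain rule, $\Phi'$ is twice the left side of \eqref{BE} for the pair $(\log p,\ pP_s\varphi)$. Use
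$$(L\log p)^2\geq-2\lambda L\log p-\lambda^2,\qquad pL\log p=Lp-p\,\Gamma(\log p),$$
with $\lambda=\frac n2(K+\frac1\tau)$. This gives
$$(\tau^2\Phi)'\geq-2(\tau+K\tau^2)\int\varphi\,LP_tf-\frac n2(1+K\tau)^2\int\varphi\,P_tf .$$
Integrate over $[0,t]$ when $t\leq1$, and write $P_t=P_1P_{t-1}$ when $t>1$. By approximation, for all bounded $f\geq\epsilon$,
$$\frac{\Gamma(P_tf)}{P_tf}\leq\alpha(t)\,\partial_tP_tf+C\Big(1+\frac1t\Big)P_tf,\qquad\alpha(t)=1+\tfrac23K\min(t,1).$$
Now $T=\int_0^\infty\rho P_t\,dt$ with $\rho=t^ke^{-t}/k!$. By Cauchy-Schwarz and an integration by parts in $t$,
$$\frac{\Gamma(Tf)}{Tf}\leq\int_0^\infty\Big(-\alpha'-\frac{k\alpha}t+\alpha+C+\frac Ct\Big)\rho\,P_tf\,dt\leq C'\,Tf$$
if $k\geq C$. Let $\epsilon\to0$. The last assertion follows by integrating the bound on $LP_tu$ in (R1).
\end{proof}

Let $\mathcal L=\{u\in V\cap L^\infty:\Gamma(u)\leq1\}$. On $\Omega\times\Omega$, the essential supremum of the functions $|u(x)-u(y)|$, $u\in\mathcal L$, is attained by a countable family $u^1,u^2,\dots$. Fix bounded representatives and set
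$$d_N(x,y)=\max_{k\leq N}|u^k(x)-u^k(y)|,\qquad d=\sup_Nd_N\in[0,\infty].$$
Truncations of $d_N(x,\cdot)$ and of $d(x,\cdot)$ belong to $\mathcal L$. Let $\Omega_\alpha$, $\alpha\geq1$, be the classes of the relation $d<\infty$ which have positive measure. We call them the \emph{components}, and denote the complement of their union by $\Omega_0$. The indicator of a component is the limit of $(1-d(x,\cdot)/R)_+$ as $R\to\infty$, so it has zero energy. Thus all the $\Omega_\alpha$, $\alpha\geq0$, are invariant under $P_t$.

\begin{prop}\label{rcd}
For $\alpha\geq1$, the Dirichlet space $(\Omega_\alpha,\mm,\cE)$ is isomorphic to an $\RCD(-K,n)$ space $(X_\alpha,d,\mm)$ with its Cheeger energy.
\end{prop}

\begin{proof}
Let $B\subset\Omega_\alpha$ be a ball of positive measure, with center $o$ and radius $R$. By Lemma \ref{T}, if $f\geq0$ then $Tf(x)\leq e^{Cd(x,y)}Tf(y)$ for almost every pair $(x,y)$. Averaging over $y\in B$ shows that $T$ is bounded from $L^2$ to $L^\infty(B)$. The same holds for $P_t$, which is $T$ composed with a bounded operator. In particular $P_t:L^2\to L^2(B)$ is Hilbert-Schmidt.

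Let $\tilde u^k$ be the truncation of $u^k-u^k(o)$ at $\pm R$. The family $P_t\tilde u^k$ is uniformly bounded and precompact in $L^2$ of every ball, hence precompact in $L^2(\Omega_\alpha)$. So the family $P_{2t}\tilde u^k$ is precompact in $L^\infty(B)$. By (R1), $|P_{2t}\tilde u^k-\tilde u^k|\leq C\sqrt t$. Therefore the $\tilde u^k$ are precompact in $L^\infty(B)$, and $(B,d)$ is totally bounded after removing a null set.

Hence $\Omega_\alpha$ is separable up to a null set. Let $X_\alpha$ be the support of $\mm$ in its metric completion. Any $u\in\mathcal L$ satisfies $|u(x)-u(y)|\leq d(x,y)$ for almost every pair. Averaging over small balls shows that $u$ agrees almost everywhere with a $1$-Lipschitz function on $X_\alpha$. The span of $\mathcal L$ is dense in $L^2$ by (R1), so $L^2(\Omega_\alpha)=L^2(X_\alpha)$. The intrinsic distance is $d$ by construction, and (R2) applies.
\end{proof}

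\section{Collapse and Gromov-Hausdorff convergence}\label{s:GH}

\begin{prop}\label{thin}
Let $\epsilon>0$ and let $\Omega_{0,i}\subset M_i$ represent $\Omega_0$. For large $i$ there is a closed set $S\subset M_i$, with $\Area(S)\leq C$ and $C$ independent of $\epsilon$, such that the components of $M_i\setminus S$ of volume at most $2\epsilon$ cover $\Omega_{0,i}$ up to volume $C\epsilon$.
\end{prop}

\begin{proof}
Put $R=1/\epsilon$. For $x\in\Omega_0$, the measure of $\{d_N(x,\cdot)\leq2R+1\}$ tends to $0$ as $N\to\infty$. Fix $N$ so that it is at most $\epsilon$ for all $x$ in a set $G\subset\Omega_0$ with $\mm(\Omega_0\setminus G)\leq\epsilon$. Partition $G$ into sets $A_1,\dots,A_J$ of $d_N$-diameter at most $1$, and pick $x_l\in A_l$. Define
$$c_l=\min\{1,(2-d_N(x_l,\cdot)/R)_+\},\qquad p_l=c_l\,T1_{A_l}.$$
Then $\sum p_l\leq1_{\Omega_0}$ and $\mm\{p_l>0\}\leq\epsilon$. By Lemma \ref{T},
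$$\sum_l\sqrt{\Gamma(p_l)}\leq C,\qquad\int p_l=\int_{A_l}Tc_l\geq(1-C\epsilon)\,\mm(A_l).$$
Take smooth optimal representatives, subtract a small constant and truncate. For large $i$ we obtain Lipschitz functions $p_l:M_i\to[0,1]$ with
$$\Vol\{p_l>0\}\leq2\epsilon,\qquad\sum\int|\nabla p_l|\leq C,\qquad\Big\|\sum p_l-1_{\Omega_{0,i}}\Big\|_1\leq C\epsilon .$$
Add $p_0=(1-\sum_{l\geq1}p_l)_+$.

We now use the rounding procedure of Kleinberg-Tardos \cite{KT02}. Draw independent uniform pairs $(l_m,t_m)\in\{0,\dots,J\}\times(0,1)$. Give $x$ the label $l_m$, where $m$ is the first index with $p_{l_m}(x)>t_m$. Almost surely all points are labeled after finitely many steps. Let $S$ be the union over $m$ of the parts of $\{p_{l_m}=t_m\}$ which are unlabeled before step $m$. It is closed, and the label is locally constant on its complement.

A point is unlabeled before step $m$ with probability at most $(1-\frac1{J+1})^{m-1}$. By the coarea formula, the expected area of $S$ is therefore at most $\sum_{l\geq0}\int|\nabla p_l|\leq C$. A point has a nonzero label with probability $\min(1,\sum_{l\geq1}p_l)$, and a label $l\geq1$ occupies volume at most $2\epsilon$. By Markov's inequality some outcome has the required properties.
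\end{proof}

\begin{prop}\label{GH}
Suppose that $X=X_\alpha$ has essential dimension $n$. Then its multiplicity satisfies $\theta\geq1$. There are compact sets $E_i\subset M_i$, with $1_{E_i}\to1_{\Omega_\alpha}$ and $\Area(\partial E_i)\to0$, which converge to $X$ in the pointed measured Gromov-Hausdorff topology for their own length metrics. For finitely many such components, the sets can be chosen disjoint.
\end{prop}

\begin{proof}
\emph{Step 1: a first excision.} By (R1), mollified truncated distance functions provide a countable family $y^k\in\cD$ with $\Gamma(y^k)\leq1$ and $d(x,x')=\sup_k|y^k(x)-y^k(x')|$ on $X$. Let $w_i^k$ be their approximants. Multiply an optimal representative of $1_{\Omega_\alpha}$ by cutoffs from Proposition \ref{bochner}, and diagonalize. After smoothing, we get functions $\xi_i\to1_{\Omega_\alpha}$ with values in $[0,1]$ and $\|\nabla\xi_i\|_2\to0$, such that for each $k$
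\begin{equation}\label{lip}
|\nabla w_i^k|\leq1+o(1)\quad\text{on }\{\xi_i\geq\tfrac14\}.
\end{equation}
For finitely many components these sets can be made disjoint, by starting from the representatives $(\xi^\alpha-\sum_{\beta\neq\alpha}\xi^\beta)_+$. By the coarea formula there is a smooth domain $U_i=\{\xi_i\geq t_i\}$, $\frac14<t_i<\frac12$, with $\Area(\partial U_i)\to0$. Let $d_i$ be its length metric, and $B_i$ the corresponding closed balls.

Let $x_i\in U_i$ be any points. Apply \eqref{lsc} to $(2\xi_i-1)_+\min(d_i(x_i,\cdot),R)$, for every $R$. This shows that $d_i(x_i,\cdot)$ converges in measure to a $1$-Lipschitz function $X\to[0,\infty]$.

\emph{Step 2: most balls have almost Euclidean volume.} We claim that, given $\epsilon>0$, for all small $r$ the set
$$G_i:=\{x\in U_i:\ \Vol B_i(x,r)\geq(1-\epsilon)\omega_nr^n\}$$
satisfies $\lim\Vol(U_i\setminus G_i)\leq\epsilon$.

Let $\epsilon'\ll\epsilon$. By (R3), up to measure $\epsilon'$, $X$ is covered by finitely many sets of the form $\{|\Gamma(v^a,v^b)-\delta_{ab}|<\epsilon'\}$ with $v^1,\dots,v^n\in\cD$. Fix one of them. Let $\Phi_i:M_i\to\mathbb R^n$ be the map formed by the approximants of the $v^a$, and let $Q$ be the distance of its Gram matrix from the identity. By Lemma \ref{graph}, the product of the corresponding $\zeta$'s with a cutoff function of $Q$ has bounded energy. By the coarea formula there is a piecewise smooth compact domain $F_i\subset U_i$, with $\Area(\partial F_i)$ bounded, on which $Q\leq3\epsilon'$, and which contains $U_i\cap\{Q<\epsilon'\}$ up to volume $o(1)$.

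For $x\in F_i$ and a unit vector $e$, lift the segment $\Phi_i(x)+[0,r]e$ through the local diffeomorphism $\Phi_i$, starting at $x$. The flow of the lifted field $e$ preserves the pullback of Lebesgue measure. Hence the points whose lift meets $\partial F_i$ have volume at most $Cr\Area(\partial F_i)$. By Fubini's theorem, outside a set of volume $O(r/\epsilon')$, all but a fraction $\epsilon'$ of the segments lift inside $F_i$. At such a point $\Vol B_i(x,(1+C\epsilon')r)\geq(1-C\epsilon')\omega_nr^n$, with $C=C(n)$. This proves the claim.

\emph{Step 3: convergence of distances.} Let $x\in X$ and $s>0$. Suppose that the limit of the $G_i$ meets $B(x,s)$ in positive measure; this is so if $\epsilon<\mm(B(x,s))$. Then we can choose $x_i\in G_i$ with $\lim|w_i^k(x_i)-y^k(x)|\leq2s$ for all $k$. Let $\phi$ be the limit of $d_i(x_i,\cdot)$. By \eqref{lip}, $\phi\geq d(x,\cdot)-2s$. So the set $\{\phi\leq r\}$ lies in $\bar B(x,r+2s)$, and it has measure at least $(1-\epsilon)\omega_nr^n$.

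There are two consequences. First, fix $\epsilon$ and $r$, take $x$ in the support of the limit of $\Vol|_{G_i}$, and let $s\to0$. We get $\theta\,\cH^n(\bar B(x,r))\geq(1-\epsilon)\omega_nr^n$. Letting $r\to0$ and then $\epsilon\to0$, (R4) gives $\theta\geq1$.

Second, since $\phi$ is $1$-Lipschitz, $\phi\leq d(x,\cdot)+2r+2s$. By a diagonal argument, for every $x\in X$ there are $x_i\in U_i$ with $d_i(x_i,\cdot)\to d(x,\cdot)$ in measure. The triangle inequality then gives $d_i(x_i,x_i')\to d(x,x')$ for any two such sequences.

\emph{Step 4: a second excision.} Fix $o\in X$ and $\epsilon>0$. Take $R\geq1/\epsilon$ with $\mm(X\setminus B(o,R))\leq\epsilon^2$. Let $\{x^l\}$ be a finite $(\epsilon^2/R)$-dense subset of $\bar B(o,2R)$ containing $o$, and put $D_i=\min_ld_i(x_i^l,\cdot)$. Then $\lim\Vol(U_i\cap\{D_i>2\epsilon\})\leq\epsilon^2$. So for large $i$ there is $t\in(2\epsilon,3\epsilon)$ such that $E_i=\{D_i\leq t\}$ has $\Area(\partial E_i)\leq3\epsilon$.

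Every point of $E_i$ is joined to some $x_i^l$ by a path in $E_i$ of length at most $3\epsilon$. If $d_i(x_i^l,x_i^m)\leq2\epsilon$, a $d_i$-geodesic between these points lies in $E_i$. Divide a geodesic of $X$ into steps of length at most $\epsilon$ and follow it by points of the net. This shows that $E_i$ is connected, and that the length distance in $E_i$ between $x_i^l$ and $x_i^m$ is at most $d(x^l,x^m)+C\epsilon$ whenever $x^l,x^m\in B(o,R)$. For all $l,m$ it is at least $d_i(x_i^l,x_i^m)$. Finally, the functions $d_i(x_i^l,\cdot)$ converge in measure. So the map sending a point of $E_i$ to a nearest $x^l$ pushes the volume to a measure within Prokhorov distance $C\epsilon$ of $\mm$. A diagonal argument as $\epsilon\to0$ finishes the proof.
\end{proof}

\section{Noncollapsed limits}\label{s:final}

We now construct the perturbation. Selecting a better sequence by penalization is a classical device going back to Ekeland. Our penalty is essentially the Dirichlet energy of the identity map to $(M,g)$, which has a favorable sign under enlargement of the metric.

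\begin{prop}\label{perturb}
Let $\sigma(M)=-nK$, and let $g$ have unit volume and $R_g\geq-nK-\delta$, with $\delta$ small. There are $(K+C\sqrt\delta,\delta_i)$-extremal metrics $\hat g_i$ on $M$, with $\delta_i\to0$, such that:
\begin{enumerate}
\item $R_{\hat g_i}\geq-nK-C\sqrt\delta$;
\item $dV_{\hat g_i}-dV_g$ has total variation at most $\Psi(\delta)$, and $|\hat g_i-g|_g\leq\Psi(\delta)$ outside a set of volume $\Psi(\delta)$;
\item in the limit space of $(M,\hat g_i)$, the components which have essential dimension less than $n$, or multiplicity greater than $1+\Psi(\delta)$, have total measure at most $\Psi(\delta)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the functional.} Let $\beta(s)=A\frac{(s-1)^2}{s+1}-(n-2)s-2$, with $A=A(n)$ so large that
$$(\sqrt s-1)^2\leq ns^{1-2/n}+\beta(s)\leq C(\sqrt s-1)^2 .$$
Note that $\beta'$ and $s\beta''$ are bounded. For a metric $h$, put $s_h=dV_h/dV_g$ and, with $\epsilon=\sqrt\delta$,
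$$\mathcal P(h)=\int\big(s_h\tr_hg+\beta(s_h)\big)dV_g,\qquad\cA(h)=\int\big(R_h+(n-2)K\big)dV_h-\epsilon\mathcal P(h).$$
By the arithmetic-geometric mean inequality, $s_h\tr_hg\geq ns_h^{1-2/n}$, so $\mathcal P\geq0$. If $h_Y$ is the unit volume Yamabe metric of $[h]$, then
\begin{equation}\label{upper}
\cA(h_Y)\leq-2K-\epsilon\mathcal P(h_Y).
\end{equation}
For $h=u^{4/(n-2)}g$ we have
$$\cA(h)\geq-2K+\int\big(Kb(u^q)-\delta u^2-C\epsilon b(u^q)\big)dV_g\geq-2K-C\delta .$$

Write $F(s)=(n-2)Ks-\epsilon\beta(s)$, so that
$$\cA(h)=\int(R_h-\epsilon\tr_hg)\,dV_h+\int F(s_h)\,dV_g .$$
Since $F'\geq c$, the direct method gives a minimizer $u\geq0$ of $\cA(u^{4/(n-2)}h)$ in each conformal class. It is nonzero, because $u=0$ gives the value $F(0)>-2K$. Its Euler-Lagrange equation implies that $\Delta_h u\geq-C(h,g)u$, so $u$ is bounded, and then smooth and positive. Choose conformal classes whose minimal values are within $\delta_i\leq\delta$ of the supremum of all minimal values, with $\delta_i\to0$. Let $\hat g=\hat g_i$ be the minimizers. Then $\cA(\hat g)\geq-2K-C\delta$, and the Euler-Lagrange equation is
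\begin{equation}\label{EL}
R_{\hat g}-\epsilon\tr_{\hat g}g=-nk,\qquad k:=\frac{F'(s_{\hat g})}{n-2}=K+O(\epsilon).
\end{equation}
This proves (1).

\emph{Step 2: extremality.} Let $g'\geq\hat g$ and $u>0$, and put $W=dV_{g'}/dV_{\hat g}$ and $y=u^qW$. The bounds on $\beta$ give
$$s^{-1}\big(F(sy)-F(s)\big)\geq F'(s)(y-1)-C\epsilon(\sqrt y-1)^2,$$
and $(\sqrt y-1)^2\leq2W(u^{q/2}-1)^2+2(W-1)$. We also have $\tr_{g'}g\leq\tr_{\hat g}g$ and the identity
$$-nk(u^2W-1)+(n-2)k(y-1)=kWb(u^q)-2k(W-1).$$
Combining these with \eqref{EL}, we obtain
\begin{multline}\label{compare}
\cA(u^{4/(n-2)}g')-\cA(\hat g)\geq\int\big(a_n|\nabla u|_{g'}^2+(R_{g'}-R_{\hat g})u^2+c_0(u^{q/2}-1)^2\big)dV_{g'}\\
-2(K+C\epsilon)\big(\Vol(g')-\Vol(\hat g)\big).
\end{multline}
When $u$ is the minimizer in $[g']$, the left side is at most $\delta_i$. This gives \eqref{ext}.

\emph{Step 3: closeness to $g$.} Write $\hat g_Y=z^{4/(n-2)}\hat g$. By \eqref{upper} and by \eqref{compare} with $g'=\hat g$,
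\begin{equation}\label{close}
\epsilon\mathcal P(\hat g_Y)+c\int\big(|\nabla z|_{\hat g}^2+(z^{q/2}-1)^2\big)dV_{\hat g}\leq C\delta .
\end{equation}
Thus $\mathcal P(\hat g_Y)\leq C\sqrt\delta$. Writing $s=s_{\hat g_Y}$, the functions $s-1$ and $s\,(\tr_{\hat g_Y}g-n)$ are therefore at most $\Psi(\delta)$ in $L^1(dV_g)$. Almost equality in the arithmetic-geometric mean inequality shows that $\hat g_Y$ is close to $g$ in measure. Together with the bound on $z$ in \eqref{close}, this proves (2). In particular $\Vol(\hat g)\leq2$.

\emph{Step 4: dimension and multiplicity.} By Nash's theorem, there is an isometric embedding $\Xi$ of $(M,g)$ into the unit ball of some $\mathbb R^N$. Put $\Xi_i=\eta(z)\Xi$. Since $\tr_{\hat g}g\,dV_{\hat g}=z^{-2}\tr_{\hat g_Y}g\,dV_{\hat g_Y}$, Step 3 gives
$$\int\big||\nabla\Xi_i|_{\hat g}^2-n\big|\,dV_{\hat g}\leq\Psi,\qquad\Psi:=\Psi(\delta).$$
It also shows that $(\Xi_i)_\#dV_{\hat g}$ is within $\Psi$ of $\cH^n|_{\Xi(M)}$ in total variation. Let $\Xi_\infty\in V^N$ be the limit of $\Xi_i$. For every union $\mathcal B$ of components and every Borel set $Z\subset\mathbb R^N$, we deduce, using \eqref{lsc},
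\begin{equation}\label{two}
\int_{\mathcal B}\Gamma(\Xi_\infty)\,d\mm\leq n\,\mm(\mathcal B)+\Psi,\qquad\mm(\Xi_\infty^{-1}(Z))\leq\cH^n(Z)+\Psi .
\end{equation}
Let $t\in(0,1)$, and let $\mathcal B$ be the union of the components with essential dimension less than $n$ or with $\theta^{2/n}\geq1+2t$. Put $A=\mathcal B\cap\{\Gamma(\Xi_\infty)\leq n(1+t)\}$. By \eqref{area} and the second inequality in \eqref{two},
$$\mm(A)\leq\Big(\frac{1+t}{1+2t}\Big)^{n/2}\mm(A)+\Psi,$$
so $\mm(A)\leq C\Psi/t$. The first inequality in \eqref{two} gives $n(1+t)(\mm(\mathcal B)-\mm(A))\leq n\,\mm(\mathcal B)+\Psi$. Hence $\mm(\mathcal B)\leq C\Psi/t^2$, and the choice $t=\Psi^{1/4}$ proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{perturb} to each $(M_j,g_j)$. Below, $o(1)$ refers to $j\to\infty$. By Propositions \ref{rcd}, \ref{GH} and \ref{perturb}, the limit space associated with $j$ consists of three parts: the set $\Omega_0$, a set of measure $o(1)$, and a finite disjoint union $Y_j$ of $\RCD(\sigma/n-o(1),n)$ spaces with multiplicities in $[1,1+o(1)]$. Distinct components of $Y_j$ are at infinite distance.

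We apply concentration-compactness to $Y_j$. Passing to subsequences, choose sequences $y_j^1,y_j^2,\ldots$ in turn. Each is chosen among the sequences diverging from the earlier ones, so that the limit measure of its unit ball is positive and at least half of the largest possible. Stop if there is no such sequence. By (R4), $(Y_j,y_j^\alpha)$ subconverges to a noncollapsed $\RCD(\sigma/n,n)$ space, which we now call $X_\alpha$. We have $\sum_\alpha\cH^n(X_\alpha)\leq1$. Hence unit balls whose centers diverge from every $y_j^\alpha$ have measure $o(1)$.

Let $N_j$ and $R_j$ tend to infinity slowly. Then the balls $B(y_j^\alpha,3R_j)$, $\alpha\leq N_j$, are disjoint, and
$$\sum_{\alpha\leq N_j}\big|\mm(B(y_j^\alpha,R))-\cH^n(X_\alpha)\big|\to0\quad\text{uniformly for }R_j/2\leq R\leq3R_j .$$
Up to measure $o(1)$, the complement of the balls $B(y_j^\alpha,R_j/2)$ is covered by finitely many unit balls with $1$-separated centers $z_j^l$ in that complement. By the Bishop-Gromov inequality, the balls $B(z_j^l,3)$ have measure $o(1)$, uniformly in $l$, and bounded overlap. So the sum of their measures is at most $C$.

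For fixed $j$ these are finitely many data. Choose $i=i(j)$ so large that Proposition \ref{thin} holds with $\epsilon=1/j$, and that the disjoint union $E$ of the sets of Proposition \ref{GH} approximates all the above balls, in distance and in total measure, to within $1/j$. We also require $\Area(\partial E)\leq1/j$, and that $E\cup\Omega_{0,i}$ omits volume $o(1)$. Let $\hat g_j$ be the metric $\hat g_{i(j)}$ constructed on $M_j$. We keep the names $y_j^\alpha$, $z_j^l$ for the corresponding points of $E$, and use the length metric of $E$.

By the coarea formula, there are radii in $(R_j,2R_j)$ such that the spheres about the $y_j^\alpha$, $\alpha\leq N_j$, have total area at most $C/R_j$. Let $E_j^\alpha$ be the corresponding closed balls. They are disjoint and (1) holds. The length metric of $E_j^\alpha$ agrees with that of $E$ on the concentric ball of half the radius, so (2) holds.

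Likewise there are spheres about the $z_j^l$, with radii in $(2,\frac52)$, of total area at most $C$. Let $S_j$ be the union of these spheres, of $\partial E$, and of the set given by Proposition \ref{thin}. Consider a component of $T_j\setminus S_j$. Either it lies in one of the balls about the $z_j^l$, or it lies in a piece of volume at most $2/j$ from Proposition \ref{thin}, or it lies in the remaining set, which has volume $o(1)$. This proves (3).

The assertions on $R_{\hat g_j}$ and $\hat g_j-g_j$ follow from Proposition \ref{perturb}. Finally $\Vol(\hat g_j)\to1$, so rescaling to unit volume affects none of the conclusions.
\end{proof}

\end{document}
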